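\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\R}{\mathbb R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Energy critical wave equation in any dimension]{Global solution to the energy critical wave equation in a bounded domain of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing energy critical wave equation with the Dirichlet boundary condition is globally well-posed in the energy space on every smooth bounded domain $\cO\subset\R^n$, $n\ge3$. For $n\ge5$ even local well-posedness on a general domain appears to have been open. We first obtain the sharp spectral cluster estimate for an exponent below $2n/(n-2)$, with no assumption on the shape of the boundary. We then turn it into Strichartz inequalities in which the time integral is taken first, and combine these with a non-concentration argument.
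\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the energy critical wave equation on a smooth bounded domain $\cO\subset\R^n$, $n\ge3$,
\begin{equation}\label{NLW}
u_{tt}+Au+|u|^{\frac4{n-2}}u=0,\qquad (u,u_t)(0)=(u_0,u_1)\in\mathcal H:=H^1_0(\cO)\times L^2(\cO),
\end{equation}
where $u$ is real and $-A$ is the Dirichlet Laplacian. On $\R^n$ the problem is globally well-posed in all dimensions, by the work of Struwe \cite{St}, Grillakis \cite{Gr} and Shatah and Struwe \cite{ShS}. That theory rests on Strichartz estimates. These survive outside a strictly convex obstacle \cite{SS95}, but some of them fail when rays can glide along the boundary \cite{Iv}.

For a general domain, Burq, Lebeau and Planchon \cite{BLP} solved the case $n=3$, see also \cite{BP}, and Blair, Smith and Sogge \cite{BSS} treated small data for $n=4$. Both papers build on the analysis by Smith and Sogge \cite{SS07} of the projections $\Pi_\lambda=1_{[\lambda,\lambda+1)}(\sqrt A)$. It is shown there that Sogge's bound \cite{So},
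\begin{equation}\label{cluster}
\|\Pi_\lambda f\|_{L^s}\le C(1+\lambda)^{\sigma(s)}\|f\|_{L^2},\qquad \sigma(s)=\frac{n-1}2-\frac ns,
\end{equation}
holds in the presence of a boundary for $s\ge5$ if $n=3$, and for $s\ge4$ if $n\ge4$. Whispering gallery modes rule it out for $s<\frac{6n+4}{3n-4}$. Equation \eqref{NLW} calls for $s\le\frac{2n}{n-2}$, which lies outside the known range once $n\ge5$. Stronger dispersive estimates are available inside strictly convex domains \cite{ILLP}. For an arbitrary domain and $n\ge5$ we know of no well-posedness result for \eqref{NLW}, even a local one.

Our aim is to settle this problem in all dimensions, see Theorem \ref{thm-main}. We start from the device on which Brze\'zniak and Rana \cite{BR} base their study of a critical stochastic wave equation in a planar domain, and which goes back to \cite{BLP} and \cite{MSS}. If $\sqrt A$ is replaced by its integer part, a free wave becomes a Fourier series in time whose coefficients are spectral clusters. As an intermediate step this gives a bound in $L^s_xL^r_t$. We keep this order of integration throughout. The nonlinear estimates then close in every dimension, as soon as \eqref{cluster} holds for one exponent $s<\frac{2n}{n-2}$.

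The existence of such an exponent, Theorem \ref{thm-cluster}, is our second result and takes most of the work. We argue by induction on scales, sorting the glancing directions by the order to which the curvature of the boundary vanishes. Except for the strictly convex directions, each part is decoupled by the theorem of Bourgain and Demeter \cite{BD} and rescaled to a lower frequency with a gain. This use of decoupling for variable coefficients is in the spirit of \cite{BHS}. In the strictly convex directions we prove tangential dispersion through any number of reflections, by means of almost conserved operators. Their symbols are a formal version of Melrose's normal form \cite{Me}, and their shape is that of the commutants in \cite{MS}. In the nonlinear part we also use the $V^2$ norms of \cite{KT,HHK} and Tao's frequency envelopes \cite{Ta}. For other uses of reversed Strichartz norms see \cite{BG}. We do not reach the conjectured exponent $\frac{6n+4}{3n-4}$ in \eqref{cluster}, and we do not treat the Neumann condition.

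The paper is arranged as follows. Section \ref{sec-not} fixes the notation and states the results we quote. Sections \ref{sec-prelim} and \ref{sec-glide} prepare the proof of the cluster estimate, which is completed in Section \ref{sec-str} together with the Strichartz estimates. Section \ref{sec-nonlin} contains the nonlinear estimates, and Section \ref{sec-approx} constructs local solutions by approximation. The main theorem is stated and proved in Section \ref{sec-main}. The almost conserved operators are built in Appendix \ref{app}.

\section{Notation and conventions}\label{sec-not}

We write $a\lesssim b$ for $a\le Cb$, $\|\cdot\|_s$ for the $L^s$ norm, $\|\cdot\|$ for the $L^2$ norm, and $\lb a\rb=(1+a^2)^{1/2}$. We fix a smooth function $\chi$ with $1_{[-1/2,1/2]}\le\chi\le1_{[-1,1]}$.

\subsection{Exponents}
We put
\begin{equation}\label{exps}
2^*=\frac{2n}{n-2},\qquad q_0=\frac{2(n+1)}{n-1},\qquad \frac1q=\frac1{2^*}+\epsilon_n,\qquad \epsilon_n=\frac1{800n^4}.
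\end{equation}
Then $1-q_0/q\ge n^{-2}$ and $\gamma:=\frac{n-1}2-\frac{n+1}q\ge\frac1{2n}$. We also put $\delta=\frac1{100n}$ and $m=4n$. Our arguments use a number of derivatives of symbols which depends only on $n$. We fix an integer $N\ge20m$ larger than twice this number.

\subsection{Tangential calculus}
Points of the half space $\R^n_+$ are written $(x,y)$, with $x\ge0$ and $y=(t,z)\in\R\times\R^{n-2}$. The dual variables are $\xi$ and $\eta=(\tau,\zeta)$. In this context $t$ is a space variable. For $h\in(0,1]$ we let $D=-ih\partial_x$. For a symbol $a(x,y,\eta)$, $a^w$ denotes its semiclassical Weyl quantization in $y$, see \cite{Zw}. With a real symbol $r$ we associate
\[
P=D^2+r^w,\quad \rho=r|_{x=0},\quad \kappa=\partial_xr|_{x=0},\quad H=(\partial_\tau\rho)^{-1}\{\rho,\cdot\},\quad \kappa_j=H^j\kappa .
\]
Thus $Ht=1$ and $H\rho=0$. The \emph{glancing set} is $\{x=\rho=0\}$. For $u\in H^2\cap H^1_0(\R^n_+)$ we put
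\[
\|u\|_P=\|u\|+\|Du\|+h^{-1}\|Pu\|.
\]

A real symbol $a$ is \emph{tame} if $|\partial^\beta a|\lesssim h^{-5\delta|\beta|}$ for $|\beta|\le N/2$. Unless $r$ is bounded, we also require its support to stay in a bounded set. A term is \emph{negligible} if it is $O(h^{10n})$ relative to the size of the function being estimated. Such terms arise from symbols with disjoint supports, and we omit them from the formulas.

Let $\fm_u$ be the Husimi measure of $u$ in the tangential variables. It is a positive measure in $(x,y,\eta)$ of mass $\|u\|^2$. For tame $a$, the symbolic calculus and one integration by parts give
\begin{align}
\lb a^wu,u\rb&=\int a\,d\fm_u+O(h^{9/10})\|u\|^2,\label{hus}\\
[P,a^w]u&=-ih\big(\{r,a\}^wu+2(\partial_xa)^wDu\big)+O(h^{9/5})\|u\|,\label{comm}\\
\int a\,d\fm_{Du}+\int ar\,d\fm_u&=\operatorname{Re}\lb Pu,a^wu\rb+O(h^{9/10})(\|u\|^2+\|Du\|^2).\label{normal}
\end{align}
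We use the Sobolev inequality in the form
\begin{equation}\label{sob}
\|v\|_s\lesssim h^{-\sigma(s)-1/2}(\|v\|+\|h\nabla v\|),\qquad 2\le s\le2^*.
\end{equation}

\subsection{Two known results}
In both statements the constants depend only on the lower bounds assumed and on finitely many derivatives of the data.

\begin{theorem}[\cite{KTZ}]\label{thm-KTZ}
Let $p$ be a real symbol on $T^*\R^n$ and let $v$ be microlocalized in a compact set. Assume that on this set the zero set of $p$ in each fibre is a regular hypersurface with definite second fundamental form. Then $\|v\|_s\lesssim h^{-\sigma(s)}(\|v\|+h^{-1}\|p^wv\|)$ for $s\ge q_0$.
\end{theorem}

\begin{theorem}[\cite{BD}]\label{thm-BD}
Let $\Sigma\subset\R^{n-1}$ be a compact piece of a hypersurface with definite second fundamental form. Let the functions $f_\nu$ have Fourier supports in the $O(k^2)$-neighbourhoods of boundedly overlapping caps of $\Sigma$ of size comparable to $k$. Then, for $2\le s\le2^*$ and $\eps>0$,
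\[
\Big\|\sum f_\nu\Big\|_s\lesssim_\eps k^{-\eps}\Big(\sum\|f_\nu\|_s^2\Big)^{1/2}.
\]
\end{theorem}

\section{Spectral cluster estimates - preliminary results}\label{sec-prelim}

We work towards the following result.

\begin{theorem}[Spectral cluster estimates]\label{thm-cluster}
Let $-A$ be the Dirichlet Laplacian of a smooth compact Riemannian manifold with boundary, of dimension $n\ge3$. Then \eqref{cluster} holds for all $s\in[q,\infty]$, where $q<\frac{2n}{n-2}$ is given by \eqref{exps}.
\end{theorem}

\begin{definition}
Fix a small $\eps_0>0$ depending on $n$. The class $\mathcal P$ consists of the symbols $r=\tau+|\zeta|^2+V(x,y,\eta)$, where $V\in C_c^\infty$ is real and $\|V\|_{C^N}\le\eps_0$. We denote by $\cQ(h_1)$ the least constant such that
\[
\|\chi(|hD_y|/2)u\|_q\le\cQ(h_1)h^{-\sigma(q)}\|u\|_P
\]
for all $h\in[h_1,1]$, $r\in\mathcal P$ and $u\in H^2\cap H_0^1(\R^n_+)$.
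\end{definition}

By \eqref{sob}, $\cQ(h)\lesssim h^{-1/2}$. The main task is to show that $\cQ$ is bounded. From now on $r\in\mathcal P$, all estimates are uniform in $r$, and
\[
K=\{0\le x\le1,\ |y|\le2,\ |\eta|\le3\}.
\]

\begin{lemma}\label{lem-NG}
Let $c>0$, and let $a$ have bounded derivatives and be supported in $K\cap\{x+|\rho|\ge c\}$. Then $\|a^wu\|_s\lesssim h^{-\sigma(s)}\|u\|_P$ for $s\in\{q_0,q\}$.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem-NG}}]
We may assume that $a$ has small support. The function $v=a^wu$ satisfies $\|v\|_P\lesssim\|u\|_P$. Any part of $v$ on which $P$ is elliptic is $O(h)\|u\|_P$ in $L^2$ together with its semiclassical gradient, so it is covered by \eqref{sob}. This disposes of large $|\xi|$. By pairing $Pv$ with $v$, it also disposes of the case $r\ge c/2$ on $\supp a$. If $x$ is bounded from below on $\supp a$, we apply Theorem \ref{thm-KTZ}.

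It remains to consider $r\le-c/2$. Let $\Lambda$ be a real bounded symbol equal to $\sqrt{-r}$ near $\supp a$. The functions $w_\pm=(D\pm\Lambda^w)v$ vanish for large $x$ and satisfy $\|(D\mp\Lambda^w)w_\pm\|\lesssim h\|u\|_P$. Hence their traces at $x=0$ are $O(\|u\|_P)$ in $L^2$. We extend them to $x<0$ as solutions of $(D\mp\Lambda^w)w_\pm=0$ and cut them off near $\supp a$. Theorem \ref{thm-KTZ} with $p=\xi\mp\Lambda$ bounds $\|w_\pm\|_s$. Finally $2\Lambda^wv=w_+-w_-$, and a microlocal inverse of $\Lambda^w$ is bounded on $L^s$.
\end{proof}

\subsection{Rescaling and decoupling}
In this subsection $k$ is small and $h^\delta\le k\le\ell\le k^{1/m}$. We consider points at which
\begin{equation}\label{flat}
x\le k\ell,\qquad|\rho|\le k^2,\qquad |\kappa_j|\le k\ell^{-1-j}\quad(0\le j<m).
\end{equation}
The last condition is automatic if $\ell=k$.

\begin{lemma}\label{lem-rescale}
Let $(z(t),\tau(t),\zeta(t))$ be an integral curve of $H$ which at $t=t_0$ passes through a point of $K$ satisfying \eqref{flat}. Let $b$ be tame and supported in
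\[
\{x\le k\ell,\ |\rho|\le k^2,\ |t-t_0|\le2\ell,\ |z-z(t)|\lesssim k\ell,\ |\zeta-\zeta(t)|\lesssim k\}.
\]
Then $v=b^wu$ satisfies
\begin{equation}\label{box}
\|v\|_q\lesssim k^\gamma\cQ(h)h^{-\sigma(q)}\ell^{-1/2}\big(\|v\|+k^{-1}\|Dv\|+\ell h^{-1}\|Pv\|\big).
\end{equation}
If $\ell=k$ and $x+|\rho|\ge k^2/8$ on $\supp b$, then \eqref{box} holds with $q_0$ in place of $q$ and without the factor $k^\gamma\cQ(h)$.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem-rescale}}]
We replace the curve by its Taylor polynomial of degree $10m$ at $t_0$, so that no derivatives are lost below. With $\dot\phi=\tau(t)+\zeta(t)\cdot\dot z(t)$, put
\[
v^\sharp(x,t,z)=e^{-i(\zeta(t)\cdot z+\phi(t))/h}v(x,t,z+z(t)).
\]
Up to an error $O(h)\|v\|$, this transforms $P$ into the operator associated with
\[
r^\sharp=r\big(x,t,z+z(t),\ \tau+\tau(t)-\dot z(t)\cdot\zeta+\dot\zeta(t)\cdot z,\ \zeta+\zeta(t)\big),
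\]
which is bounded in $C^N$. On the axis $x=z=\tau=\zeta=0$, Hamilton's equations say that $r^\sharp$ is a constant $O(k^2)$ and that $\partial_zr^\sharp=\partial_\zeta r^\sharp=0$, to order $5m$ in $t-t_0$. Moreover $\partial_t^j\partial_xr^\sharp=\kappa_j=O(k\ell^{-1-j})$ at $t_0$ for $j\le5m$. For $j\ge m$ this holds because $\ell^m\le k$.

Let $\tilde k=C_1k$, with $C_1$ large. We substitute
\[
(x,z)=\tilde k\ell(\bar x,\bar z),\quad t-t_0=\ell\bar t,\quad \zeta=\tilde k\bar\zeta,\quad\tau=\tilde k^2\bar\tau,\quad \bar h=\frac h{\tilde k^2\ell}\in[h,1],
\]
and divide the operator by $\tilde k^2$. By Taylor's formula of order $5m$, the new symbol is
\[
\tilde k^{-2}r^\sharp=c_0\bar\tau+Q_0(\bar\zeta)+O(C_1^{-1})+O_{C_1}(\ell)
\]
in $C^N$ on a fixed ball, where $c_0>0$ and $Q_0$ is a positive definite quadratic form. A bounded linear change of $(\bar t,\bar z)$ turns the main part into $\bar\tau+|\bar\zeta|^2$. The rescaled function is microlocalized where $(\bar x,\bar y)$ is bounded and $|\bar\eta|\lesssim C_1^{-1}$. So, for $C_1$ large and then $k$ small, the symbol agrees with an element of $\mathcal P$ near the microsupport.

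We apply the definition of $\cQ$ and scale back. This gives \eqref{box}, because
\[
\big(\ell(k\ell)^{n-1}\big)^{\frac1q-\frac12}(k^2\ell)^{\sigma(q)}=k^\gamma\ell^{-1/2}.
\]
For the last assertion we use Lemma \ref{lem-NG} in place of $\cQ$. The power of $k$ is then zero.
\end{proof}

\begin{proposition}\label{prop-dec}
Let $a$ be tame and supported in the part of $K$ where \eqref{flat} holds. Assume that
\begin{equation}\label{adapted}
|a|+k\ell|\partial_xa|+\ell|\{r,a\}|\le C_0.
\end{equation}
Then, for small $h$ and with a constant depending only on $n$ and $C_0$,
\begin{equation}\label{dec}
\|a^wu\|_q\lesssim k^{\gamma/2}\cQ(h)h^{-\sigma(q)}\Big(\ell^{-1/2}\fm_u(\supp a)^{1/2}+\|u\|_P\Big).
\end{equation}
If $\ell=k$ and $x+|\rho|\ge k^2/8$ on $\supp a$, then also
\begin{equation}\label{crude}
\|a^wu\|_{q_0}\lesssim k^{-1}h^{-\sigma(q_0)}\|u\|_P.
\end{equation}
\end{proposition}

\begin{proof}[\textbf{Proof of Proposition \ref{prop-dec}}]
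For $t_0\in\ell\mathbb Z$ let $(Y,Z)$ be the value of $(z,\zeta)$ at $t=t_0$ along the flow of $H$. We take smooth partitions of unity in $t$ at scale $\ell$, then in $Y$ at scale $k\ell$ and in $Z$ at scale $k$. This writes $a=\sum b_\nu$, with $O(k^{-3n})$ boundedly overlapping terms, and Lemma \ref{lem-rescale} applies to each of them. Since $HY=HZ=0$ and $r-\rho=O(x)$, the $b_\nu$ satisfy \eqref{adapted} with a larger constant. Also $|r|\lesssim k^2$ on $\supp a$. Hence, by \eqref{hus}--\eqref{normal}, the functions $v_\nu=b_\nu^wu$ satisfy
\begin{equation}\label{sq}
\sum_\nu\big(\|v_\nu\|^2+k^{-2}\|Dv_\nu\|^2+\ell^2h^{-2}\|Pv_\nu\|^2\big)\lesssim\fm_u(\supp a)+(\ell^2+h^{1/2})\|u\|_P^2.
\end{equation}

Let $\sum_i\varphi_i(y)^q=1$, where $\varphi_i$ is a bump function of width $k^2$ centred at $y_i$. Fix $x$ and $i$. The semiclassical Fourier transform of $\varphi_iv_\nu$ is supported within $O(k^2)$ of a cap of size $O(k)$ on the surface $\{\rho(y_i,\cdot)=0\}$. For those $\nu$ for which $\varphi_iv_\nu$ is not negligible, these caps overlap boundedly. Indeed, $y_i$ and the cap determine $t_0$, $Y$ and $Z$ up to $O(\ell)$, $O(k\ell)$ and $O(k)$. Theorem \ref{thm-BD} and the Minkowski inequality in $(x,i)$ give
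\[
\|a^wu\|_q\lesssim k^{-\gamma/2}\Big(\sum_\nu\|v_\nu\|_q^2\Big)^{1/2}.
\]
Together with \eqref{box} and \eqref{sq} this proves \eqref{dec}. The proof of \eqref{crude} is the same.
\end{proof}

\subsection{Mass of thin sets}

\begin{lemma}\label{lem-mass}
Let $c>0$.
\begin{itemize}
\item[(i)] Let $f=t$ or $f=\kappa_j$ with $j<m$. For $k\ge h^\delta$ and $f_0\in\R$,
\[
\fm_u\big(K\cap\{x\le k^2,\ |Hf|\ge c,\ |f-f_0|\le k\}\big)\lesssim_ck\|u\|_P^2.
\]
\item[(ii)] For $k>0$, and $h$ small depending on $k$ and $c$,
\[
\fm_u\big(K\cap\{x\le k^2,\ |\rho|\le k^2,\ \kappa\le-c\}\big)\lesssim_ck\|u\|_P^2.
\]
\end{itemize}
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem-mass}}]
We may assume that $k$ is small and that $\|u\|_P=1$.

(i) Consider the part where $Hf\ge c$, the other being symmetric. Let $\varphi$ be a cut-off, independent of $k$, which equals $1$ on it and is supported where $\{r,f\}\ge c/4$. Put $b=\varphi^2\arctan((f-f_0)/k)$. Since $b^w$ preserves the boundary condition, $\lb[P,b^w]u,u\rb=O(h)$. By \eqref{comm}, $\int\varphi^2k^{-1}\lb(f-f_0)/k\rb^{-2}d\fm_u\lesssim1$, as required.

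(ii) Let now $\varphi$ be supported where $\partial_xr\le-c/2$. Let $F>0$ be smooth, with $F(s)=(k^2-s)^{-1/2}$ for $s\le k^2/2$. Put $b=\varphi^2F(r)$ and $B=((\varphi F(r)^{1/2})^w)^2\ge0$. By \eqref{normal}, the region $\{r\ge k^2/2\}$ contributes $o(1)$ to all the integrals below as $h\to0$. Since $|s|F(s)^2\le1$ for $s\le k^2/2$, \eqref{normal} also gives $\|BDu\|+\|\{b,r\}^wDu\|\lesssim1$. Integrating by parts, we find
\begin{align*}
O(1)&=2\operatorname{Re}\lb Pu,B\partial_xu\rb\\
&=\lb BDu,Du\rb_{x=0}+\int\partial_xb\,d\fm_{Du}-\int\partial_x(br)\,d\fm_u+O(1).
\end{align*}
The boundary term is non-negative. By \eqref{normal}, the two integrals add up to
\[
\int\varphi^2|\partial_xr|\,\big(2rF'(r)+F(r)\big)\,d\fm_u+O(1).
\]
It remains to note that $2sF'(s)+F(s)=k^2(k^2-s)^{-3/2}$ for $s\le k^2/2$.
\end{proof}

\section{Estimates near strictly convex directions}\label{sec-glide}

In this section $a$ has bounded derivatives and is supported in $K\cap\{\kappa\ge c\}$. Constants may depend on these bounds and on $c>0$. Let $\chi_\theta=\chi(x/\theta^2)\chi(\rho/\theta^2)$. For small dyadic $\theta\ge2h^\delta$ we put $a_\theta=a(\chi_\theta-\chi_{\theta/2})$. For the last dyadic value $\theta\in[h^\delta,2h^\delta)$ we put $a_\theta=a\chi_\theta$.

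\begin{proposition}\label{prop-glide}
For all sufficiently small dyadic $\theta\ge h^\delta$,
\[
\|a_\theta^wu\|_q\lesssim\theta^{\frac1{8n}}(1+\cQ(h))h^{-\sigma(q)}\|u\|_P.
\]
\end{proposition}

\subsection{Reductions}
We may assume that $\supp a$ has small diameter and is close to the glancing set. We first modify $r$ away from it. Let $\rho'=\tau+\psi(y,\zeta)(\rho-\tau)$, where $\psi$ is a fixed cut-off equal to $1$ on a large ball. Let $g$ be smooth, odd, non-decreasing and eventually constant, with $g(s)=s$ for $|s|\le1$. Let $\tilde\kappa\ge c/2$ equal $(r-\rho)/x$ near $\supp a$, and equal $c$ outside a compact set on which $x$ is so small that $|x\partial_\tau\tilde\kappa|\le\frac14$. Put
\[
\tilde\rho=g(\rho'),\qquad\tilde r=\tilde\rho+g(x)\tilde\kappa,\qquad\tilde P=D^2+\tilde r^w,\qquad G=(\tilde P-iLh)^{-1}.
\]
Here $\tilde P$ carries the Dirichlet condition and is self-adjoint, and the constant $L\ge1$ is chosen below. A microlocal cut-off to the set where $r=\tilde r$ is bounded from $\|\cdot\|_P$ to $\|\cdot\|_{\tilde P}$, and conversely. So we may assume that $u=hGf$ with $\|f\|=1$.

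Next we localize the normal frequency. Let $S=\chi(D/(C_2\theta))$ act on odd extensions in $x$, with $C_2$ large. The function $v=a_\theta^wu$ satisfies $D^2v+b^wv=O(h^{3/4})$, where $b$ is a cut-off version of $r$ and $\theta^{-2}b$ is tame. The even extension of $b^w$ is Lipschitz in $x$, so $[S,b^w]=O(h^{3/4})$. Thus $v_1=(1-S)v$ satisfies
\[
\tfrac14C_2^2\theta^2\|v_1\|^2\le\|Dv_1\|^2\lesssim\theta^2\|v_1\|^2+h^{3/4}\|v_1\|.
\]
By \eqref{sob}, $\|v_1\|_q\lesssim h^{1/6-\sigma(q)}$, which is acceptable. We are left with the operators
\begin{equation}\label{TT}
\cT=Sa_\theta^whG,\qquad\cK=\cT\cT^*=\frac1{2iL}Sa_\theta^w(hG-hG^*)a_\theta^wS.
\end{equation}

\subsection{Packets}
Fix $T\in[\theta,1]$ and put
\[
M_0=100n^2,\qquad\omega=\max\{(h/T)^{1/2},\theta^{M_0}\},\qquad c_*^2=\theta^{-1}(\omega/h)^n.
\]
Then $h^{1/2}\le\omega\le\theta^3$ and $h/\omega\le T\omega$.

Let $(x_0,y_0,\eta)$ be within $O(\theta^2)$ of $\supp a_\theta$ and let $|\xi|\lesssim\theta$. A \emph{packet} centred at $(x_0,y_0,\xi,\eta)$ is a function on $\R^n_+$ which, up to a negligible term, has the form
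\[
\phi=c_*\sum_\pm e^{i(\pm\xi x+\eta\cdot y)/h}\,\psi_\pm\Big(\frac{\omega(\pm x-x_0)}{\theta h},\frac{\omega(y-y_0)}h\Big).
\]
Here $\psi_\pm$ obey uniform Schwartz bounds, to the finite order needed, and have bounded Fourier support in the second variable. Thus $\|\phi\|\lesssim1$. Bounded symbols which are smooth at scale $\theta^2$ map packets to packets. We write $O_\flat(\lambda)$ for $\lambda$ times a packet with the same centre. If $b$ has bounded derivatives, Taylor's formula gives
\begin{equation}\label{eig}
\begin{gathered}
\big(b^w-b(x_0,y_0,\eta)\big)\phi=O_\flat\big(T\omega+\omega|\nabla_\eta b(x_0,y_0,\eta)|\big),\\
(xD-x_0\xi)\phi=O_\flat(\theta\omega),\qquad(D^2-\xi^2)\phi=O_\flat(\omega).
\end{gathered}
\end{equation}
Let $J$ be the ideal generated by $g(x)$, $\tilde\rho$ and $h$ among the symbols with bounded derivatives.

\begin{lemma}\label{lem-packet}
Let $M\in\mathbb N$, and let $L$ be large depending on $M$. For packets $\phi,\tilde\phi$ the following hold, for $G^*$ as well as for $G$.
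\begin{itemize}
\item[(i)] $\|hG\phi\|\lesssim(h/\omega)^{1/2}$ and $|\lb hG\phi,\tilde\phi\rb|\lesssim h/\omega$.
\item[(ii)] If $\phi|_{x=0}=0$, then $\|hG\phi\|\lesssim(h/\omega)^{1/2}\lb p/\omega\rb^{-1}$, where $p=\xi^2+r(x_0,y_0,\eta)$.
\item[(iii)] If $e_0,e_1\in J^M$, then $\|(e_0^w+e_1^wD)hG\phi\|\lesssim\theta^{M/2}(h/\omega)^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem-packet}}]
Put $u=hG\phi$.

(i) Let $v=\chi(2\tilde\rho)^wu$ and $P'=D^2+(\rho'+g(x)\tilde\kappa)^w$. Then $P'v=h\phi+O(h)\|u\|$. For $t_1\in\R$ put $F=\arctan(\omega(t-t_1)/h)$ and $w_{t_1}=\lb\omega(t-t_1)/h\rb^{-1}$. The $\tau$-derivative of the symbol of $P'$ is within $\frac13$ of $1$. Expanding $F$ to first order in the kernel of the commutator, we get $i[P',F]=\omega w_{t_1}(1+R)w_{t_1}$ with $\|R\|\le\frac13+O(\omega)$. Hence, with $y_0=(t_0,z_0)$,
\[
\omega\|w_{t_1}v\|^2\lesssim h\|w_{t_0}v\|+h\|u\|^2,\qquad L\|u\|^2\le|\lb\phi,u\rb|\lesssim\|w_{t_0}v\|.
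\]
Taking first $t_1=t_0$ and then any $t_1$, we obtain $\|w_{t_1}v\|+\|u\|^2\lesssim h/\omega$. This implies (i).

(ii) By \eqref{eig}, $p\phi=(\tilde P-iLh)\phi+O_\flat(\omega)$. We apply $hG$ and use (i).

(iii) Let $w=\lb\tilde\rho/\theta^2\rb^{2M}$ and $U=w^wu$. The calculus with the order function $w$ gives
\begin{equation}\label{U}
(\tilde P-iLh)U=hw^w\phi-ihb^wU+O(h^{3/2})\|U\|,
\end{equation}
where $b=\{\tilde r,w\}/w$. Since $\{\tilde r,\tilde\rho\}=O(g(x))$, we have $|b|\lesssim_M\beta:=g(x)(\theta^4+\tilde\rho^2)^{-1/2}$.

We apply \eqref{normal} to $U$, with the non-negative symbol $g(x)/(\theta^4+\tilde\rho^2)$. Using $\tilde r\ge\frac c2g(x)-|\tilde\rho|$ and \eqref{U}, we get
\[
\frac c2\int\beta^2d\fm_U\le\int\beta\,d\fm_U+\|U\|^2+h^{3/2}.
\]
Therefore $\|b^wU\|\le C_M(\|U\|+h^{3/4})$, where $C_M\ge1$ does not depend on $L$ once $h$ is small. Now $\|G\|\le(Lh)^{-1}$ and $w^w\phi$ is a packet. For $L\ge4C_M$, \eqref{U} and (i) give $\|U\|\lesssim(h/\omega)^{1/2}$. So the part of $u$ microlocalized in $\{|\tilde\rho|\ge\theta\}$ is $O(\theta^M(h/\omega)^{1/2})$.

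In the region $\{|\tilde\rho|\le8\theta,\ x\ge C\theta\}$ we have $\tilde r\ge\theta$, and $\phi$ is negligible. Let $b_1,b_2$ be tame and supported there, with $b_2=1$ near $\supp b_1$. Pairing $\tilde Pb_1^wu$ with $b_1^wu$, we obtain
\[
\|b_1^wu\|+\|Db_1^wu\|\lesssim h^{1/2}(\|b_2^wu\|+\|Db_2^wu\|).
\]
By iteration, $u$ is negligible in this region.

Thus $u=u'+u''$, where $u'$ is microlocalized in $\{x+|\tilde\rho|\lesssim\theta\}$ and $\|u''\|\lesssim\theta^M(h/\omega)^{1/2}$. Both terms vanish at $x=0$, and both are $O((h/\omega)^{1/2})$ together with their images under $D^2$. On the microsupport of $u'$ the symbols $e_i$ are $O(\theta^M)$. For $u''$ we use $\|Du''\|^2\le\|u''\|\|D^2u''\|$.
\end{proof}

\subsection{Tangential dispersion}

\begin{lemma}\label{lem-kernel}
Let $X=(x_0,t_0,z_0)$ and $\tilde X=(\tilde x_0,\tilde t_0,\tilde z_0)$, with $T\le|t_0-\tilde t_0|\le4T$. If $L$ is large, the kernel of $\cK$ satisfies
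\[
|\cK(\tilde X,X)|\lesssim\theta^{1/2}h^{1-n}\omega^{n-2}.
\]
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem-kernel}}]
We take a partition of unity in frequency, at scale $\omega$ in $\eta$ and $\omega/\theta$ in $\xi$. It writes $a_\theta^wS\delta_X=c_*\sum\phi$, a sum of $O(\omega^{-n})$ packets vanishing at $x=0$, with centres $(X,\xi,\eta)$ on a lattice. Likewise $a_\theta^wS\delta_{\tilde X}=c_*\sum\tilde\phi$.

\textbf{Step 1. Most pairs do not interact.}
We apply Lemma \ref{lem-cons} at $t_0$. For the Cauchy data we take cut-off versions of $z$, of $\zeta$ and of $\rho$. Let $\Gamma\in\R^{n-2}$, $\Xi\in\R^{n-2}$ and $Z\in\R$ be the values of the corresponding principal symbols $b_0+b_1\xi$ at the centre of $\phi$. Let $\tilde\Gamma,\tilde\Xi,\tilde Z$ be their values at the centre of $\tilde\phi$. With $\omega'=\theta^{-\frac1{8n}}\omega$, we call the pair \emph{matched} if
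\[
|\Gamma-\tilde\Gamma|\le T\omega',\qquad|\Xi-\tilde\Xi|\le\omega',\qquad|Z-\tilde Z|\le\omega'.
\]

Let $B,B'$ be the operators belonging to one component, and let $\lambda,\tilde\lambda$ be its two values. By \eqref{inter},
\begin{align*}
(\lambda-\tilde\lambda)\lb hG\phi,\tilde\phi\rb={}&\lb hG\phi,(B^*-\tilde\lambda)\tilde\phi\rb-\lb hG(B'-\lambda)\phi,\tilde\phi\rb\\
&-\lb(e_0^w+e_1^wD)hG\phi,hG^*\tilde\phi\rb.
\end{align*}
Since $b_1$ is divisible by $x$, \eqref{eig} shows that $(B'-\lambda)\phi$ and $(B^*-\tilde\lambda)\tilde\phi$ are $O_\flat(\omega)$. For the components of $\Gamma$ they are $O_\flat(T\omega)$, because then $\nabla_\eta b_0$ vanishes at $x=0$, $t=t_0$. The last term is $O(\theta^{M/2}h/\omega)$ by Lemma \ref{lem-packet}.

So for a pair which is not matched, $\lb hG\phi,\tilde\phi\rb$ equals $\theta^{1/(8n)}$ times two expressions of the same kind, plus $O(\theta^{M/2-M_0-1}h/\omega)$. We take $M$ large and iterate a number of times depending only on $n$. By Lemma \ref{lem-packet}(i) the result is $O(\omega^{3n}h/\omega)$. The same holds for $G^*$, after exchanging the two packets. In view of \eqref{TT}, the total contribution of these pairs is acceptable.

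By Lemma \ref{lem-packet}(ii), the matched pairs contribute at most a constant times
\[
\theta^{-1}(\omega/h)^{n-1}\Sigma,\qquad\Sigma=\sum_{\text{matched}}\lb p/\omega\rb^{-1}\lb\tilde p/\omega\rb^{-1}.
\]
It suffices to show that $\Sigma\lesssim\theta^{3/2}/\omega$.

\textbf{Step 2. Counting matched pairs.}
The functions $\Gamma/T$, $\Xi$, $Z$ and $p$ vary by $O(\omega)$ over a lattice cell, whose volume is $\omega^n/\theta$. So we may replace the sum by an integral. At $X$ we use the variables $(\zeta,s,\alpha)$ given by $\rho=\theta^2s$ and $\xi=\theta\alpha$, and similarly at $\tilde X$. They range over a bounded set, and the total Jacobian is $O(\theta^6)$. Put
\[
W=\big(T^{-1}(\Gamma-\tilde\Gamma),\ \Xi-\tilde\Xi,\ \theta^{-2}p,\ \theta^{-2}\tilde p\big),\qquad F=\theta^{-2}(Z-\tilde Z).
\]
Let $(z_*(\tilde\zeta),\zeta_*(\tilde\zeta))$ be the value at $t_0$ of the integral curve of $H$ in $\{\rho=0\}$ through $(\tilde t_0,\tilde z_0,\tilde\zeta)$. Recall that $T\ge\theta$. By Lemma \ref{lem-cons}, up to errors which are $O(\theta)$ in $C^2$,
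\[
W=\Big(\frac{z_0-z_*}T,\ \zeta-\zeta_*,\ \alpha^2+s+\frac{x_0}{\theta^2}\kappa,\ \tilde\alpha^2+\tilde s+\frac{\tilde x_0}{\theta^2}\kappa\Big),\qquad F=s-c_1(\tilde\zeta)\tilde s.
\]
Here $c_1$ is bounded above and away from zero, and $\kappa$ is evaluated at the glancing points given by $\zeta$ and by $\tilde\zeta$ respectively.

We have $\partial z_*/\partial\tilde\zeta=(t_0-\tilde t_0)(2I+O(\eps_0))$ and $\partial\zeta_*/\partial\tilde\zeta=I+O(\eps_0)$. Hence, for fixed $(\alpha,\tilde\alpha)$, the map $(\zeta,\tilde\zeta,s,\tilde s)\mapsto W$ is a diffeomorphism with uniform $C^2$ bounds. On a level set of $W$, the variables $\zeta$, $\tilde\zeta$, $s+\alpha^2$ and $\tilde s+\tilde\alpha^2$ are constant up to $O(\theta)$ in $C^2$. So on this level set $F$ is a function of $(\alpha,\tilde\alpha)$ whose Hessian is $\operatorname{diag}(-2,2c_1)+O(\theta)$, with $c_1$ constant.

For such a function, $\{|F|\le\eps\}$ has area $O(\eps\log(2+\eps^{-1}))$. Indeed, $\{|\nabla F|\le2\lambda\}$ has diameter $O(\lambda)$. By convexity or concavity, $\{|F|\le\eps,\ |\partial_iF|\ge\lambda/2\}$ meets each line parallel to the $i$-th axis in length $O(\eps/\lambda)$. It remains to sum over dyadic $\lambda\ge\sqrt\eps$.

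We take $\eps=C\omega'/\theta^2$ and then integrate in $W$. Since $\omega\ge\theta^{M_0}$, this yields
\[
\Sigma\lesssim\frac{\theta^2}{\omega^{2n}}\,\theta^6\,(\omega')^{2n-4}\Big(\frac\omega{\theta^2}\Big)^2\frac{\omega'}{\theta^2}\,|\log\theta|^3\lesssim\frac{\theta^{3/2}}\omega.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop-glide}}]
We bound $\cK:L^{q'}\to L^q$. We partition the $(t,\tilde t)$ plane into products $I\times I'$ of dyadic intervals of two kinds: equal or adjacent intervals of length $\theta$, and Whitney pairs of length $T\ge\theta$ at distance between $T$ and $2T$. For each length, an interval has $O(1)$ partners. So it suffices to bound one block $1_I\cK1_{I'}$ of each kind and to sum over the $O(|\log\theta|)$ values of $T$.

For the first kind, we apply \eqref{dec} with $k=\ell=\theta$ to $a_\theta$ times a cut-off in $t$ of width $O(\theta)$. By Lemma \ref{lem-mass}(i) with $f=t$,
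\[
\|1_I\cT\|_{2\to q}\lesssim\theta^{\gamma/2}\cQ(h)h^{-\sigma(q)}.
\]

For a Whitney pair, Lemma \ref{lem-mass}(i) gives $\|1_I\cK1_{I'}\|_{2\to2}\lesssim T$. Suppose first that $\omega=(h/T)^{1/2}$, so that $T/h\le\theta^{-2M_0}$. Interpolation with Lemma \ref{lem-kernel} gives
\[
\|1_I\cK1_{I'}\|_{q'\to q}\lesssim h^{-2\sigma(q)}\theta^{\frac1n-\epsilon_n}(T/h)^{n\epsilon_n}\le h^{-2\sigma(q)}\theta^{\frac1{2n}}.
\]
Otherwise $\omega=\theta^{M_0}\ge h^{1/2}$, so $\theta$ is not the last dyadic value. Then \eqref{crude} gives $\|\cK\|_{q_0'\to q_0}\lesssim\theta^{-2}h^{-2\sigma(q_0)}$. Since $1-q_0/q\ge n^{-2}$, interpolation with Lemma \ref{lem-kernel} gives the bound $\theta^{98}h^{-2\sigma(q)}$.

As $\|\cT\|_{2\to q}^2=\|\cK\|_{q'\to q}$, the proposition follows.
\end{proof}

\section{Spectral cluster and Strichartz estimates}\label{sec-str}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-cluster}}]
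We consider symbols $a$ which are supported in $K$ and satisfy $|a|\le1$. They may depend on $r\in\mathcal P$, but their derivatives are bounded uniformly in $r$ and $h$. We call $a$ \emph{removable} if for every $\eps>0$ there is $C$ such that
\[
\|a^wu\|_q\le(C+\eps\cQ(h))h^{-\sigma(q)}\|u\|_P
\]
for all $r$, $h$ and $u$. By \eqref{sob} only small $h$ matter. By Lemma \ref{lem-NG}, symbols supported away from the glancing set are removable.

\textbf{Step 1. Finite type.} We show by induction on $j<m$ that, for every $c>0$, a symbol $a$ supported in $\{|\kappa_j|\ge c\}$ is removable.

Let $j=0$ and let $k$ be a small dyadic number. The part $a(1-\chi_k)$ is removable. If $\kappa\ge c$, we write $a\chi_k=\sum_{\theta\le k}a_\theta$ and use Proposition \ref{prop-glide}. If $\kappa\le-c$, we apply \eqref{dec} with $\ell=k$ to $a\chi_k$ and use Lemma \ref{lem-mass}(ii). In both cases the coefficient of $\cQ(h)$ tends to $0$ with $k$.

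Let $j\ge1$. We apply \eqref{dec} with $\ell=k$ to $a\chi_k\chi(\kappa_{j-1}/k)$. Since $H\kappa_{j-1}=\kappa_j$, Lemma \ref{lem-mass}(i) shows that the coefficient of $\cQ(h)$ is $O_c(k^{\gamma/2})$. We fix $k$ so that it is at most $\eps/2$. The rest of $a$ is the sum of a symbol supported away from the glancing set and one supported in $\{|\kappa_{j-1}|\ge k/2\}$. Both are removable.

\textbf{Step 2. $\cQ$ is bounded.} Let $a$ be a fixed cut-off supported in $K$. Let $\ell=k^{1/m}$ and
\[
a'=a\,\chi\Big(\frac x{k\ell}\Big)\chi\Big(\frac\rho{k^2}\Big)\prod_{j<m}\chi\Big(\frac{\ell^{1+j}\kappa_j}k\Big).
\]
On $\supp a'$ condition \eqref{flat} holds, and
\[
\{r,\rho\}=O(x|\kappa_1|+x^2)=O(k^2/\ell),\qquad\{r,\kappa_j\}=O(|\kappa_{j+1}|+x)=O(k\ell^{-2-j}).
\]
So \eqref{adapted} holds. By \eqref{dec}, the coefficient of $\cQ(h)$ for $a'$ is $O(k^{\gamma/2}\ell^{-1/2})=O(k^{1/(8n)})$. For fixed $k$, the symbol $a-a'$ is removable by Step 1. Hence $a$ is removable.

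Now we cut $u$ off to bounded tangential frequencies and take a partition of unity $(\varphi_i)$ in $(x,y)$ at unit scale. Then $\sum\|\varphi_iu\|_P^2\lesssim\|u\|_P^2$. The interior pieces are covered by the proof of Lemma \ref{lem-NG}, and $\mathcal P$ is invariant under translations in $y$. As $q\ge2$, we obtain $\cQ(h)\le C+\frac12\cQ(h)$. Since $\cQ(h)$ is finite, it is bounded.

\textbf{Step 3. The manifold.} Let $\lambda$ be large, $h=1/\lambda$ and $u=\Pi_\lambda f$, so that $\|(h^2A-1)u\|\lesssim h\|u\|$. In the interior we use Theorem \ref{thm-KTZ}. In boundary normal coordinates, a localization of $u$ has $\|\cdot\|_P$ norm $O(\|u\|)$, where $r=|\eta|^2_{(x,y)}-1$. Away from the glancing set, including the region of large $|\eta|$, the proof of Lemma \ref{lem-NG} applies.

At a glancing point we choose coordinates in which the metric is the identity and $\eta=(1,0)$. Then $\partial_\tau\rho>0$ and $\partial^2_\zeta\rho$ is positive definite. The change of variables in the proof of Lemma \ref{lem-rescale}, with $\ell=k$ small and fixed, maps a neighbourhood of this point into the setting of $\mathcal P$. By Step 2 and compactness, \eqref{cluster} holds for $s=q$.

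For $s>q$ we write $u=e^{-h^2A}\Pi_\lambda e^{h^2A}u$ and use the heat kernel bound $\|e^{-h^2A}\|_{q\to s}\lesssim h^{n/s-n/q}$.
\end{proof}

From now on $x\in\cO$, $t$ is time and $I$ is a compact interval with $|I|\le1$. We write $L^s_xL^r_t$ for $L^s(\cO;L^r(I))$. For a real function $u$ we put $v(t)=e^{-it\sqrt A}(u_t+i\sqrt Au)$ and
\[
|u|_I=\sup_{t\in I}\|v(t)\|+\sup\Big(\sum_i\|v(t_{i+1})-v(t_i)\|^2\Big)^{1/2},
\]
where the last supremum is over the partitions of $I$. Note that $v'=e^{-it\sqrt A}(u_{tt}+Au)$.

\begin{theorem}[Strichartz estimates]\label{thm-str}
Let $q\le s<\infty$, $2<r<\infty$ and $\beta=\frac n2-\frac ns-\frac1r$. For $j\in\{0,1\}$,
\begin{align}
\|\nabla^je^{it\sqrt A}f\|_{L^s_xL^r_t}&\lesssim\|A^{(\beta+j)/2}f\|,\label{str1}\\
\|\nabla^ju\|_{L^s_xL^r_t}&\lesssim|A^{(\beta+j-1)/2}u|_I,\label{str2}
\end{align}
where in \eqref{str2} the function $v$ on the right is assumed continuous.
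\end{theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-str}}]
By elliptic regularity, $\|\nabla\Pi_kf\|_s^2\lesssim\|\Pi_kf\|_s\|A\Pi_kf\|_s$. So Theorem \ref{thm-cluster} gives $\|\nabla^j\Pi_kf\|_s\lesssim\lb k\rb^{\sigma(s)+j}\|\Pi_kf\|$.

We now follow \cite{BLP,BR}. Let $\Lambda=\sum_{k\ge0}k\Pi_k$. The Sobolev embedding on the circle and the Minkowski inequality give
\[
\|\nabla^je^{it\Lambda}f\|_{L^s_xL^r_t}^2\lesssim\Big\|\sum_k\lb k\rb^{1-\frac2r}|\nabla^j\Pi_kf|^2\Big\|_{s/2}\lesssim\|A^{(\beta+j)/2}f\|^2.
\]
Since $\|\sqrt A-\Lambda\|\le1$, estimate \eqref{str1} follows from
\[
e^{it\sqrt A}f=e^{it\Lambda}f+i\int_0^te^{i(t-t')\Lambda}(\sqrt A-\Lambda)e^{it'\sqrt A}f\,dt'.
\]

A continuous function whose supremum and $2$-variation are at most $1$ is a uniformly convergent sum $\sum_{l\ge0}v_l$, where $v_l$ is a step function with $O(4^l)$ steps and values of norm $O(2^{-l})$, see \cite{KT,HHK}. By \eqref{str1} and the Minkowski inequality, the $l$-th term contributes $O(2^{-l}4^{l/\min(s,r)})$. These numbers are summable, which proves \eqref{str2}.
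\end{proof}

\section{Local well-posedness - preliminary results}\label{sec-nonlin}

Let $\alpha=\frac4{n-2}$. For $1\le j\le\infty$ let $f_j(u)=\min(|u|,j)^\alpha u$ and $F_j(u)=\int_0^uf_j$. We write $f=f_\infty$ and $F=F_\infty$. We define
\begin{equation}\label{pq}
\frac1p=\frac12-n\epsilon_n,\qquad\frac\alpha{\bar q}=1-\frac2q,\qquad\frac\alpha{\bar p}=1-\frac2p,
\end{equation}
and
\[
S_I=L^q_xL^p_t,\qquad S_I'=L^{q'}_xL^{p'}_t,\qquad Z_I=L^{\bar q}_xL^{\bar p}_t.
\]
Then $2<p<q<\bar q<\bar p$. In Theorem \ref{thm-str}, $\beta=\frac12$ for $S_I$ and $\beta=1$ for $Z_I$. By the H\"older inequality,
\begin{equation}\label{hold}
\||u|^\alpha w\|_{S_I'}\le\|u\|_{Z_I}^\alpha\|w\|_{S_I}.
\end{equation}
Since $p',q'\le2$, every partition $(I_i)$ of $I$ satisfies
\begin{equation}\label{sub}
\sum_i\|g\|_{S'_{I_i}}^2\le\|g\|^2_{S'_I}.
\end{equation}

\begin{definition}\label{def-sol}
A solution of \eqref{NLW} on an interval is a distributional solution such that $(u,u_t)$ is continuous with values in $\mathcal H$, and $u\in Z_I$ for every compact subinterval $I$.
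\end{definition}

\begin{lemma}\label{lem-unique}
Two solutions with the same initial data coincide.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem-unique}}]
Their difference $w=u-\tilde u$ belongs to $Z_I\subset S_I$. Suppose that $(w,w_t)$ vanishes at a point of $I$. By \eqref{str2}, the dual of \eqref{str1}, \eqref{sub} and \eqref{hold},
\[
\|w\|_{S_I}\lesssim|A^{-1/4}w|_I\lesssim\|f(u)-f(\tilde u)\|_{S'_I}\lesssim(\|u\|_{Z_I}+\|\tilde u\|_{Z_I})^\alpha\|w\|_{S_I}.
\]
So $w=0$ on $I$ if $I$ is short, and the lemma follows.
\end{proof}

Let $u_\mu=\varphi_\mu(\sqrt A)u$, $\mu=1,2,4,\dots$, be a smooth dyadic decomposition, and let $u_{\le\lambda}=\sum_{\mu\le\lambda}u_\mu$. With $\nu=\frac1{2\bar p}$ and $\frac1{p_\pm}=\frac1{\bar p}\pm\nu$ we put
\[
c_\mu=|u_\mu|_I,\quad w_\mu=\mu^{\frac12}\|u_\mu\|_{S_I}+\mu^{-\frac12}\|\nabla u_\mu\|_{S_I},\quad y_\mu=\sum_\pm\mu^{\pm\nu}\|u_\mu\|_{L^{\bar q}_xL^{p_\pm}_t},
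\]
and
\[
X_I(u)=\|c\|_{\ell^2},\qquad W_I(u)=\|w\|_{\ell^2},\qquad Y_I(u)=\|y\|_{\ell^{\bar q}}.
\]
By \eqref{str2}, $w_\mu+y_\mu\lesssim c_\mu$. If $X_I(u)<\infty$, dominated convergence shows that $W$ and $Y$ depend continuously on the endpoints of a subinterval and vanish as it shrinks to a point.

For fixed $x$ we use the real interpolation identity $(L^{p_+},L^{p_-})_{1/2,\bar p}=L^{\bar p}$. Since $\bar q\le\bar p$, it gives
\begin{equation}\label{ZY}
\|u\|_{Z_I}+\sup_\lambda\|u_{\le\lambda}\|_{Z_I}\lesssim Y_I(u).
\end{equation}
Let $\vartheta=q/\bar q$. The H\"older inequality and \eqref{str2} with $(s,r)=(q,\vartheta p_\pm)$ give
\begin{equation}\label{refined}
y_\mu\lesssim c_\mu^{\vartheta}\big(\mu^{-\frac{n-2}2}\|u_\mu\|_{L^\infty(I\times\cO)}\big)^{1-\vartheta}.
\end{equation}

\begin{lemma}\label{lem-nonlin}
Let $(u,u_t)\in C(I;\mathcal H)$ solve $u_{tt}+Au+f_j(u)=0$, with $X_I(u)<\infty$. Let $u^{\rm lin}$ be the free wave with the same data at a point of $I$. Then, uniformly in $j$,
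\begin{equation}\label{env}
|(u-u^{\rm lin})_\lambda|_I\lesssim Y_I(u)^\alpha\sum_\mu\min\Big(\frac\lambda\mu,\frac\mu\lambda\Big)^{1/2}w_\mu.
\end{equation}
In particular, $X_I(u-u^{\rm lin})\lesssim Y_I(u)^\alpha W_I(u)$.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma \ref{lem-nonlin}}]
Let $\|g\|=1$ and $\psi=e^{it\sqrt A}g_\lambda$. Since $f_j(u_{\le\lambda})$ vanishes on $\partial\cO$,
\[
\lb f_j(u),\psi\rb=\lb f_j(u)-f_j(u_{\le\lambda}),\psi\rb+\lb\nabla f_j(u_{\le\lambda}),\nabla A^{-1}\psi\rb.
\]
By \eqref{str1}, $\|\psi\|_{S_I}\lesssim\lambda^{1/2}$ and $\|\nabla A^{-1}\psi\|_{S_I}\lesssim\lambda^{-1/2}$. We integrate over the intervals of a partition and use \eqref{sub}. This bounds the left side of \eqref{env} by a constant times
\[
\lambda^{1/2}\|f_j(u)-f_j(u_{\le\lambda})\|_{S_I'}+\lambda^{-1/2}\|\nabla f_j(u_{\le\lambda})\|_{S_I'}.
\]
As $|f_j'(u)|\lesssim|u|^\alpha$, the claim follows from \eqref{hold} and \eqref{ZY}.
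\end{proof}

\section{The approximation problem}\label{sec-approx}

For $j<\infty$ the function $f_j$ is Lipschitz. So the equation
\begin{equation}\label{approx}
u_{tt}+Au+f_j(u)=0
\end{equation}
has a global solution for all data in $\mathcal H$. For this solution $X_I(u)<\infty$, because $f_j(u)\in L^1(I;L^2)$. If the data lie in $D(A)\times H_0^1$, then $(u,u_t)$ is locally bounded in that space.

\begin{proposition}\label{prop-local}
For every $(u_0,u_1)\in\mathcal H$ there exist an interval $I$ around $0$ and a solution $u$ of \eqref{NLW} on $I$ with $X_I(u)<\infty$. Let $u^j$ solve \eqref{approx} with data converging to $(u_0,u_1)$ in $\mathcal H$. Then $(u^j,u^j_t)\to(u,u_t)$ in $C(I;\mathcal H)$. The same holds for the solutions of \eqref{NLW} with these data.
\end{proposition}

\begin{proof}[\textbf{Proof of Proposition \ref{prop-local}}]
Let $\eps$ be small, and choose $I$ so that $Y_I+W_I<\eps$ for the free wave with data $(u_0,u_1)$. The same then holds for all nearby data. By Lemma \ref{lem-nonlin}, on every subinterval containing $0$ the quantity $R=Y(u^j)+W(u^j)$ satisfies $R\le\eps+CR^{1+\alpha}$. By continuity, $R\le2\eps$ on $I$.

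Let $d^j_\mu$ be the $\mathcal H$-norm of the $\mu$-th piece of the data. We insert $w_\mu\lesssim c_\mu$ in \eqref{env} and absorb the small term. This gives
\begin{equation}\label{tail}
|u^j_\lambda|_I\lesssim\sum_\mu\min(\lambda/\mu,\mu/\lambda)^{1/4}d^j_\mu.
\end{equation}
So the high frequencies of $(u^j,u_t^j)$ are small in $C(I;\mathcal H)$, uniformly in $j$. The low frequencies lie in a finite dimensional space. They are equicontinuous, because $f_j(u^j)$ is bounded in $H^{-1}$. Hence the sequence is relatively compact in $C(I;\mathcal H)$.

Every limit solves \eqref{NLW} and satisfies \eqref{tail}, so it has $X_I(u)<\infty$. By Lemma \ref{lem-unique} there is only one limit. The last assertion follows from \eqref{tail} by the same compactness argument.
\end{proof}

Let $e=\frac12u_t^2+\frac12|\nabla u|^2+F(u)$. Let $\psi(t,x)$ be a smooth function and let $V(t,x)$ be a smooth vector field tangent to $\partial\cO$. The solution of Proposition \ref{prop-local} satisfies
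\begin{align}
\frac d{dt}\int\psi e&=\int\psi_te-u_t\nabla\psi\cdot\nabla u,\label{id1}\\
\frac d{dt}\int u_tV\cdot\nabla u&=\int u_tV_t\cdot\nabla u+\operatorname{div}V\Big(\frac{|\nabla u|^2-u_t^2}2+F(u)\Big)-\sum_{i,l}\partial_iV_l\,\partial_iu\,\partial_lu,\label{id2}\\
\frac d{dt}\int\psi uu_t&=\int\psi_tuu_t+\psi\big(u_t^2-|\nabla u|^2-uf(u)\big)-u\nabla\psi\cdot\nabla u.\label{id3}
\end{align}
Indeed, for $H^2$ solutions of \eqref{approx} these identities follow by integration by parts, with no boundary terms. They pass to the limit by Proposition \ref{prop-local}. In particular, the energy $E=\int e$ is conserved.

\section{The main result}\label{sec-main}

\begin{theorem}\label{thm-main}
Let $n\ge3$ and let $\cO\subset\R^n$ be a smooth bounded domain. For every $(u_0,u_1)\in H_0^1(\cO)\times L^2(\cO)$, problem \eqref{NLW} has a unique solution $u$ on $\R$ in the sense of Definition \ref{def-sol}. This solution conserves the energy and belongs to $L^{\frac{2(n+1)}{n-2}}([-T,T]\times\cO)$ for every $T>0$. The map $(u_0,u_1)\mapsto(u,u_t)$ is continuous from $\mathcal H$ to $C([-T,T];\mathcal H)$.
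\end{theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{thm-main}}]
Uniqueness is Lemma \ref{lem-unique}. Gluing the solutions of Proposition \ref{prop-local}, we obtain a solution on a maximal interval $[0,T^*)$, with $X_I(u)<\infty$ on compact subintervals. Suppose that $T^*<\infty$.

\textbf{Step 1. The potential energy does not concentrate.}
This step adapts the arguments of \cite{St,Gr,ShS,BLP}. Fix a point of $\overline\cO$ and take it as the origin. In this step only, $t$ stands for $T^*-t$, and $u$ is extended by zero outside $\cO$. Let $E(t,R)=\int_{|x|<R}e$. By \eqref{id1}, $E(t,t+a)$ is non-decreasing in $t$ for each $a\ge0$. In particular $E(t,t)$ has a limit as $t\to0$, and $E(t,t+a)\le E(t_1,t_1+a)$ for $t\le t_1$. Letting $t$, $a$ and $t_1$ tend to $0$ in this order, we get
\begin{equation}\label{ext}
\lim_{a\to0}\limsup_{t\to0}\int_{t<|x|<t+a}e=0.
\end{equation}
By the H\"older inequality it follows that $\epsilon(t)=\int_{t<|x|<2t}(e+u^2/t^2)\to0$.

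There is a smooth vector field $V_0=x+O(|x|^2)$ tangent to $\partial\cO$ near the origin. If the origin is on the boundary, we take the radial field in a chart which flattens $\partial\cO$. Let $\psi=\chi(|x|/2t)$, $b=\frac{n-1}2$ and
\[
M(t)=\int\psi\,\big(te+u_tV_0\cdot\nabla u+buu_t\big).
\]
Then $M(t)=O(t)$. Since $2^*b-(n+1)=\frac2{n-2}$, identities \eqref{id1}--\eqref{id3} give
\[
M'(t)=-\frac2{n-2}\int\psi F(u)+O(t+\epsilon(t)).
\]
Hence $M(t)\le o(t)$.

For the lower bound, let $g=\nabla u+bxu/|x|^2$. On $\{|x|<t\}$ we have $|u_t(x\cdot\nabla u+bu)|\le\frac t2(u_t^2+|g|^2)$. Moreover,
\[
\int_{|x|<t}|g|^2=\int_{|x|<t}\Big(|\nabla u|^2+b(b-n+2)\frac{u^2}{|x|^2}\Big)+\frac bt\int_{|x|=t}u^2\le\int_{|x|<t}|\nabla u|^2+C\epsilon(t),
\]
by $b\le n-2$ and the trace inequality on the annulus. So $M(t)\ge t\int_{|x|<t}F(u)-o(t)$. We conclude that $\int_{|x|<t}F(u)\to0$.

We return to the original time. By \eqref{ext} and the compactness of $\overline\cO$, for every $\eps>0$ there exist $a>0$ and $t_1<T^*$ such that
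\begin{equation}\label{nonconc}
\|u(t)\|_{L^{2^*}(B(x,a))}\le\eps,\qquad x\in\cO,\quad t\in[t_1,T^*).
\end{equation}

\textbf{Step 2. Continuation.}
The Dirichlet heat kernel is dominated by the Gaussian. By \cite{DOS}, the kernel $K_\mu$ of $\varphi_\mu(\sqrt A)$ therefore satisfies $\|\lb\mu|x-\cdot|\rb^lK_\mu(x,\cdot)\|\lesssim_l\mu^{n/2}$ for every $l$. With \eqref{nonconc} and the H\"older inequality this gives
\[
\mu^{-\frac{n-2}2}\|u_\mu(t)\|_\infty\lesssim\eps+(\mu a)^{-1}E^{1/2^*}\lesssim\eps
\]
for $\mu>\mu_0=\mu_0(\eps,a,E)$. The numbers $y_\mu$ with $\mu\le\mu_0$ are at most $C(\mu_0,E)|I|^{1/p_-}$. So we can move $t_1$ closer to $T^*$ and deduce from \eqref{refined} that
\begin{equation}\label{boot}
Y_I(u)\lesssim\eps+\eps^{1-\vartheta}X_I(u)^\vartheta,\qquad I=[t_1,t],\quad t<T^*.
\end{equation}

By Lemma \ref{lem-nonlin} there is $\eps_1>0$ such that $Y_I(u)\le\eps_1$ implies $X_I(u)\lesssim E^{1/2}$. If $\eps$ is small depending on $E$, \eqref{boot} then gives $Y_I(u)\le\eps_1/2$. By continuity in $t$, we have $X_{[t_1,t]}(u)\lesssim E^{1/2}$ for all $t<T^*$.

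Each dyadic piece thus has finite $2$-variation on $[t_1,T^*)$, and these norms are square summable. Hence $(u,u_t)(t)$ converges in $\mathcal H$ as $t\to T^*$. Proposition \ref{prop-local} extends $u$ beyond $T^*$, which is a contradiction. So $T^*=\infty$, and negative times are treated in the same way.

\textbf{Step 3. The remaining assertions.}
We have $|u|_I\lesssim X_I(u)$. So the space-time bound is \eqref{str2} with $s=r=\frac{2(n+1)}{n-2}$, for which $\beta=1$. The trajectory over $[-T,T]$ is compact in $\mathcal H$, so the interval in Proposition \ref{prop-local} can be chosen uniformly along it. Continuous dependence follows by applying that proposition finitely many times.
\end{proof}

\appendix

\section{Almost conserved operators}\label{app}

We use the notation of Section \ref{sec-glide}, but write $r,\rho,\kappa$ for $\tilde r,\tilde\rho,\tilde\kappa|_{x=0}$. Near the glancing set we use $(x,\rho,t,z,\zeta)$ as coordinates. We let $J_0$ be the ideal generated there by $x$ and $\rho$.

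\begin{lemma}\label{lem-cons}
Let $M\ge2$, $|t_0|\le3$, $l\in\{0,1\}$, and let $f(z,\zeta)\in C_c^\infty$ be real. There are symbols $b_0,b_1$, polynomial in $h$ and with uniformly bounded derivatives, such that $b_1|_{x=0}=0$ and the operators
\[
B=b_0^w+b_1^wD,\qquad B'=B-2ih(\partial_xb_1)^w
\]
satisfy
\begin{equation}\label{inter}
(\tilde P-iLh)B-B'(\tilde P-iLh)=h(e_0^w+e_1^wD),\qquad e_0,e_1\in J^M.
\end{equation}
The principal parts of $b_0$ and $b_1$ are real. Near the glancing set, the principal part of $b_0$ equals $f\rho^l$ on $\{x=0,\ t=t_0\}$. It equals $c_l\rho^l$ modulo $J_0^{l+1}$, where $H(\kappa^{2l/3}c_l)=0$ on the glancing set.
\end{lemma}

Since $b_1|_{x=0}=0$, the operator $B$ preserves the Dirichlet condition. So \eqref{inter} gives $BG-GB'=hG(e_0^w+e_1^wD)G$ on packets, which is the form used in Lemma \ref{lem-kernel}.

\begin{proof}[\textbf{Proof of Lemma \ref{lem-cons}}]
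We expand $[\tilde P,B]$ and substitute $D^2=(\tilde P-iLh)-r^w+iLh$ in the term $-2ih(\partial_xb_1)^wD^2$. This gives the identity in \eqref{inter}, with
\[
ie_1=2\partial_xb_0+\{r,b_1\}+O(h),\qquad ie_0=\{r,b_0\}-2r\partial_xb_1-(\partial_xr)b_1+O(h).
\]
So at each order in $h$ below $M$ we have to solve
\begin{equation}\label{sys}
2\partial_xb_0+\{r,b_1\}=g_1,\qquad\{r,b_0\}-2r\partial_xb_1-(\partial_xr)b_1=g_0\qquad\text{mod }J_0^M.
\end{equation}
Here $g_0,g_1$ are determined by the previous orders and vanish at order zero.

We look for polynomials in $(x,\rho)$ with coefficients depending on $(t,z,\zeta)$, and argue by induction on the degree $j$. Since $\{r,x\}=0$ and $\{r,\rho\}=O(x)$, the operator $\{r,\cdot\}$ does not lower the degree. We write the parts of degree $j$ as
\[
b_0^{(j)}=c_j\rho^j+x\,d_j(x,\rho),\qquad b_1^{(j)}=\sum_{i=1}^j\beta_ix^i\rho^{j-i}.
\]
The first equation of \eqref{sys}, in degree $j-1$, determines $d_j$. In the second equation, in degree $j$, we use $r=\rho+\kappa x$ modulo $J_0^2$ and
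\[
\big(2(\rho+\kappa x)\partial_x+\kappa\big)x^i\rho^{j-i}=(2i+1)\kappa x^i\rho^{j-i}+2ix^{i-1}\rho^{j-i+1}.
\]
As $\kappa\ge c/2$, the coefficients of $x^i\rho^{j-i}$ for $i=j,\dots,1$ determine $\beta_j,\dots,\beta_1$ in turn. Only $\beta_1$ involves $c_j$, through $3\kappa\beta_1=-jc_j\{\rho,\kappa\}+{}$known terms. The coefficient of $\rho^j$ then gives the transport equation
\[
\{\rho,c_j\}+\frac{2j}3\,\frac{\{\rho,\kappa\}}\kappa\,c_j=\text{known terms}.
\]
We solve it along $H$ with data at $t=t_0$. The datum is $f$ for $j=l$ at order zero in $h$, and $0$ in all other cases.

For large $|(y,\zeta)|$ we have $r=\tau+cx$ near the glancing set. It follows by induction that all the coefficients vanish for large $|(z,\zeta)|$. It also follows that, for large $|t|$, $b_1=0$ and $b_0$ does not depend on $t$ or $x$. So the symbols are bounded with their derivatives. Finally we multiply them by a fixed cut-off in $(x,\rho)$ equal to $1$ near the glancing set. The errors this creates lie in $J^M$.
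\end{proof}

\begin{thebibliography}{99}

\bibitem{BG} M. Beceanu, M. Goldberg, \emph{Strichartz estimates and maximal operators for the wave equation in $\R^3$}, J. Funct. Anal. 266 (2014).

\bibitem{BHS} D. Beltran, J. Hickman, C. D. Sogge, \emph{Variable coefficient Wolff-type inequalities and sharp local smoothing estimates for wave equations on manifolds}, Anal. PDE 13 (2020).

\bibitem{BSS} M. D. Blair, H. F. Smith, C. D. Sogge, \emph{Strichartz estimates for the wave equation on manifolds with boundary}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

\bibitem{BD} J. Bourgain, C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).

\bibitem{BR} Z. Brze\'zniak, N. Rana, \emph{Local solution to an energy critical 2-D stochastic wave equation with exponential nonlinearity in a bounded domain}, arXiv preprint (2019).

\bibitem{BLP} N. Burq, G. Lebeau, F. Planchon, \emph{Global existence for energy critical waves in 3-D domains}, J. Amer. Math. Soc. 21 (2008).

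\bibitem{BP} N. Burq, F. Planchon, \emph{Global existence for energy critical waves in 3-D domains: Neumann boundary conditions}, Amer. J. Math. 131 (2009).

\bibitem{DOS} X. T. Duong, E. M. Ouhabaz, A. Sikora, \emph{Plancherel-type estimates and sharp spectral multipliers}, J. Funct. Anal. 196 (2002).

\bibitem{Gr} M. Grillakis, \emph{Regularity and asymptotic behaviour of the wave equation with a critical nonlinearity}, Ann. of Math. 132 (1990).

\bibitem{HHK} M. Hadac, S. Herr, H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

\bibitem{Iv} O. Ivanovici, \emph{Counterexamples to the Strichartz inequalities for the wave equation in general domains with boundary}, J. Eur. Math. Soc. 14 (2012).

\bibitem{ILLP} O. Ivanovici, R. Lascar, G. Lebeau, F. Planchon, \emph{Dispersion for the wave equation inside strictly convex domains II: the general case}, Ann. PDE 9 (2023).

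\bibitem{KT} H. Koch, D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005).

\bibitem{KTZ} H. Koch, D. Tataru, M. Zworski, \emph{Semiclassical $L^p$ estimates}, Ann. Henri Poincar\'e 8 (2007).

\bibitem{Me} R. B. Melrose, \emph{Equivalence of glancing hypersurfaces}, Invent. Math. 37 (1976).

\bibitem{MS} R. B. Melrose, J. Sj\"ostrand, \emph{Singularities of boundary value problems I}, Comm. Pure Appl. Math. 31 (1978).

\bibitem{MSS} G. Mockenhaupt, A. Seeger, C. D. Sogge, \emph{Local smoothing of Fourier integral operators and Carleson--Sj\"olin estimates}, J. Amer. Math. Soc. 6 (1993).

\bibitem{ShS} J. Shatah, M. Struwe, \emph{Well-posedness in the energy space for semilinear wave equations with critical growth}, Internat. Math. Res. Notices (1994).

\bibitem{SS95} H. F. Smith, C. D. Sogge, \emph{On the critical semilinear wave equation outside convex obstacles}, J. Amer. Math. Soc. 8 (1995).

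\bibitem{SS07} H. F. Smith, C. D. Sogge, \emph{On the $L^p$ norm of spectral clusters for compact manifolds with boundary}, Acta Math. 198 (2007).

\bibitem{So} C. D. Sogge, \emph{Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds}, J. Funct. Anal. 77 (1988).

\bibitem{St} M. Struwe, \emph{Globally regular solutions to the $u^5$ Klein--Gordon equation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 15 (1988).

\bibitem{Ta} T. Tao, \emph{Global regularity of wave maps I. Small critical Sobolev norm in high dimension}, Internat. Math. Res. Notices (2001).

\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Graduate Studies in Mathematics 138, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
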